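# The optimal stability exponent for convex caps and closed convex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex cap, or a closed convex surface, is determined up to congruence by its intrinsic metric. We prove that if the metric changes by at most $\varepsilon$, then the surface moves by at most $\varepsilon^{1/2}$ times a power of $\log(1/\varepsilon)$. No regularity is assumed, and the exponent $1/2$ is optimal. The best earlier exponent was Volkov's $1/24$.

## 1. Results

A *convex body* is a compact convex subset of $\mathbb R^3$ with nonempty interior. A *convex cap* is a convex body in $\{x_3\ge0\}$ that contains its orthogonal projection to $\{x_3=0\}$. Its *upper boundary* is its boundary minus the relative interior of the base. Surfaces carry their intrinsic metrics. An *$\varepsilon$-isometry* is a homeomorphism that changes every distance by at most $\varepsilon$.

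**Previous results.** Alexandrov [A] proved that every disk with a convex polyhedral metric is the upper boundary of a unique, possibly degenerate, cap. Izmestiev [I] gave a variational proof. Pogorelov [Po] proved uniqueness for arbitrary closed convex surfaces, and hence for arbitrary caps.

The *Cohn-Vossen problem* asks for a quantitative form of this uniqueness. The strongest general answer I know is Volkov's [Vo]: an $\varepsilon$-isometry changes Euclidean distances by at most $C\varepsilon^{1/24}$, where $C$ depends on the diameters (see [Be, §2] and [Pr, §1.1]). Prosanov [Pr] reports gaps in Volkov's argument and poses the problem of recovering a proof.

**New results.** Let $K,K'$ be convex bodies whose boundaries have intrinsic diameter at most $1$. Let $f:\partial K\to\partial K'$ be an $\varepsilon$-isometry, with $0<\varepsilon\le1/2$.

**Theorem 1.** *There is an absolute constant $A$ such that, if $K$ contains a ball of radius $r$, then some isometry $G$ of $\mathbb R^3$ satisfies*
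$$|f(x)-Gx|\le C(r)\,\varepsilon^{1/2}\log^A(1/\varepsilon)\qquad(x\in\partial K).$$

**Theorem 2.** *There is an absolute constant $C$ such that, with no assumption on the inradius,*
$$\big|\,|f(x)-f(y)|-|x-y|\,\big|\le C\varepsilon^{1/20}\qquad(x,y\in\partial K).$$

**Corollary 3.** *Both estimates hold for an $\varepsilon$-isometry between the upper boundaries of two convex caps, if these have diameter at most $1/2$. The heights of corresponding points obey the same bounds.*

*Proof.* Double both caps across the base plane. In the double, the distance between two points of the same half is unchanged. The distance from $x$ to the mirror image of $y$ is the minimum of $d(x,b)+d(b,y)$ over rim points $b$. So the doubled map is a $2\varepsilon$-isometry. The height of a point is half its Euclidean distance to its mirror image. ∎

**The exponent $1/2$ is optimal**, even for polyhedral caps. Erect a pyramid of small height $t$ on the top face of a fixed cube. The vertical projection, extended by the identity on the other faces, is $(1+O(t^2))$-bi-Lipschitz. So $\varepsilon=O(t^2)$, while the distance between the centres of the top and the bottom changes by $t$.

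I do not know whether the logarithm in Theorem 1, or the dependence on $r$, can be removed.

**Method and credits.** Sections 2 and 3 prove Theorem 2 by a degree count. They use no earlier rigidity theorem. The count is a nonlinear relative of the index arguments for infinitesimal rigidity in [Ve].

Sections 4 and 5 show that the mid-surface $\frac12(x+f(x))$ is almost convex and that $f(x)-x$ is almost an infinitesimal bending of it. The mid-surface is a classical device of Cohn-Vossen and Pogorelov.

Section 6 proves a linear estimate that loses only a logarithm. It uses Reilly's formula as Kolesnikov and Milman do [KM], and an obstacle decomposition like the one used for Riesz transforms in [OSS]. The smoothing in Section 7 uses the logarithmic Laplace transform, as in [BE].

## 2. Counting coincidences

We may assume that $K$ and $K'$ are smooth. Indeed, approximating them by smooth bodies and composing $f$ with radial projections changes all distances arbitrarily little [BBI, Lemma 10.2.7].

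Let $X:S\to\partial K$ be a homeomorphism from a sphere $S$, and put $X'=f\circ X$. After reflecting $K'$ if necessary, $X$ and $X'$ are both positively oriented. Let $N_x,N'_x$ be the outer unit normals at $Xx,X'x$. Let $d,d'$ be the two intrinsic metrics on $S$, so that $|d-d'|\le\varepsilon$. Put $\eta=\sqrt\varepsilon$.

Let $M=S\times\mathbb R$, with halves $M_\pm=\{\pm t\ge0\}$, and identify $S$ with $S\times\{0\}$. A point $z=(x,t)$ has *foot* $x$ and *gap* $|t|$. With $t^\pm=\max(\pm t,0)$, define
$$Pz=Xx+t^-N_x,\qquad P'z=X'x+t^+N'_x,\qquad n(z)=t^+N'_x-t^-N_x .$$

We identify $M_+$ with $\mathbb R^3\setminus\operatorname{int}K'$ by $P'$, and $M_-$ with $\mathbb R^3\setminus\operatorname{int}K$ by $P$. Segments and distances within one half refer to these charts. In them $\pm n$ is the identity minus the nearest-point projection, which is $1$-Lipschitz on $\mathbb R^3$. Exchanging $K$ and $K'$ exchanges the halves.

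For $z,w\in M$ and $R\in O(3)$ put
$$Q(z,w)=|P'z-P'w|^2-|Pz-Pw|^2,\qquad \Phi_R=P'-RP .$$

**Lemma 2.1.** *Suppose that $[z,w]\subset M_\pm$, and that $|n-n(z)|\ge\rho\ge0$ at some point of this segment. Then*
$$\pm Q(z,w)\ge\rho^2-2\varepsilon\min(|z-w|,1)-\varepsilon^2\ge\rho^2-3\eta^2 .$$
*In the case of $M_+$ we also have $|Pz-Pw|\le|z-w|+\varepsilon$.*

*Proof.* Consider $M_+$, and let $x,y$ be the feet. Along the segment $P'=X'+n$, and $\langle\dot X',\dot n\rangle\ge0$ by convexity. Hence
$$|z-w|\ge\int\big(|\dot X'|^2+|\dot n|^2\big)^{1/2}\ge\big(d'(x,y)^2+\rho^2\big)^{1/2}.$$
On the other hand, $|Pz-Pw|\le d(x,y)\le d'(x,y)+\varepsilon$. ∎

**Lemma 2.2.** *There is a local diffeomorphism $\tilde\Phi_R:\{|t|\ge2\eta\}\to\mathbb R^3$ with $|\tilde\Phi_R-\Phi_R|\le3\eta$ and the following property. Let $\operatorname{dist}(b,\Phi_R(S))>5\eta$, and let $j$ be the winding number of $\Phi_R|_S$ about $b$. Then $b$ has exactly $1-j$ preimages under $\tilde\Phi_R$ in $M_+$, and exactly $1+j\det R$ in $M_-$.*

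*In particular, if $\det R=1$, then $b$ has exactly two preimages.*

*Proof.* On $M_+$, let $\bar P(z)$ be the mean of $P$ over the ball $B(z,\eta)$. This is a $C^1$ map. Its derivative in a unit direction is the integral of the increments of $P$ along the parallel chords of the ball, divided by the volume. So Lemma 2.1 gives
$$\|D\bar P\|\le1+\frac{\varepsilon\pi\eta^2}{\frac43\pi\eta^3}<1+\eta .$$

Fix $o\in K$. Put $\tilde P=o+(\bar P-o)/(1+\eta)$ and $\tilde\Phi_Rz=z-R\tilde Pz$. Then $|\tilde P-P|\le3\eta$ and $\|D\tilde P\|<1$. So $\tilde\Phi_R$ has positive Jacobian, and the number of preimages equals the degree.

The winding number about $b$ is $1$ on a large sphere. On $\{t=2\eta\}$ it is $j$, because there the map is $5\eta$-close to $\Phi_R|_S$. The degree is therefore $1-j$.

On $M_-$, apply the same argument to $P-R^{-1}P'=-R^{-1}\Phi_R$. Its winding number about $-R^{-1}b$ is $-j\det R$. ∎

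For $z=(x,t)$ and $0<\rho\le|t|/2$, let $U(z,\rho)$ be the set of $w$ in the same half such that $|n-n(z)|<\rho$ on all of $[z,w]$. It is a bounded open set.

**Lemma 2.3.** *Let $\rho\le\min(|t|/2,\ell)$ and $\rho^2\ge100\eta\ell$. Assume that*
$$|\Phi_Rw-\Phi_Rz|\ge\rho\quad\text{for all }w\in\overline{U(z,\rho)}\text{ with }|w-z|=\ell.\tag{H}$$
*Then $\tilde\Phi_R$ has a continuous right inverse on the ball $B(\Phi_Rz,\rho^2/8\ell)$, with values in $U=U(z,\rho)\cap B(z,\ell)$.*

*Proof.* By symmetry we may take $z\in M_+$. For $w\in\partial U$, Lemma 2.1 and (H) give
$$2\langle\Phi_Rw-\Phi_Rz,\,w-z\rangle=Q(z,w)+|\Phi_Rw-\Phi_Rz|^2\ge\rho^2-3\eta^2\ge\rho^2/2 .$$
So $\Phi_R|_U$ has degree $1$ at $\Phi_Rz$, and $|\Phi_Rw-\Phi_Rz|\ge\rho^2/4\ell$ on $\partial U$. Since $3\eta<\rho^2/8\ell$, the map $\tilde\Phi_R|_U$ has degree $1$ at every point of the stated ball. Its Jacobian is positive, so the preimage in $U$ is unique and varies continuously. ∎

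We call this inverse a *branch at $z$*. Since $\tilde\Phi_R$ is a local diffeomorphism, two branches that differ at one point differ on the whole intersection of their balls.

To *slide* a point means to increase its gap within its half, keeping the foot. Sliding moves the $\Phi_R$-image along a line at unit speed.

## 3. Proof of Theorem 2

In this section $c$ and $C$ are absolute constants. By symmetry, suppose that
$$|Xx_1-Xx_2|-|X'x_1-X'x_2|=s>0 .$$
We must show that $s^{10}\le C\eta$. We may assume that $s^4/\eta$ is large.

Put $z_1=(x_1,s/2)$. By continuity there is $z_2=(x_2,t_2)\in M_+$ with $Q(z_1,z_2)=0$. The triangle inequality gives $|n(z_1)-n(z_2)|\ge s$, so $t_2\ge s/2$.

**A third point.** For $u\in S$ and $i=1,2$, consider the function $t\mapsto Q(z_i,(u,t))$. On $t\le0$ it increases strictly from $-\infty$. There are two possibilities.

- If $\langle N'_u,P'z_i-X'u\rangle<0$, it increases strictly on all of $\mathbb R$ and tends to $+\infty$.
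- Otherwise every segment from $z_i$ to $(u,t)$, $t\ge0$, lies in $M_+$. Then $Q(z_i,u)\ge s^2/4-3\eta^2>0$ by Lemma 2.1.

So the smallest zero $\sigma_i(u)$ exists. It is continuous in $u$, since it is continuous on each of the two open sets $\{\langle N'_u,P'z_i-X'u\rangle<0\}$ and $\{Q(z_i,u)>0\}$, which cover $S$.

We have $\sigma_i(x_i)<0$. The segment $[z_1,z_2]$ does not lie in $M_+$, by Lemma 2.1, so $\sigma_1(x_2)=t_2>0$ and $\sigma_2(x_1)=s/2>0$. Thus $\sigma_1-\sigma_2$ changes sign. Hence some $z_3=(u,\sigma)$ satisfies $\sigma=\sigma_1(u)=\sigma_2(u)$.

The triangles $(Pz_i)_{i\le3}$ and $(P'z_i)_{i\le3}$ are congruent. So there is $R\in SO(3)$ with
$$\Phi_Rz_1=\Phi_Rz_2=\Phi_Rz_3=:b_0 .$$

**Three branches.** We use Lemma 2.3 with $\ell=3$, for which (H) is vacuous. With $\rho=s/4$ we get branches at $z_1$ and $z_2$ on $B(b_0,r_1)$, where $r_1=s^2/384$. Their images are disjoint and lie in $\{t>s/4\}$.

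*Case $\sigma\le s/8$.* Slide $z_3$ by any amount in $[r_1/4,r_1/2]$, and take the branch there with $\rho=r_1/8$. It is defined on a ball of radius $cr_1^2$ inside $B(b_0,r_1)$, and its image lies in $\{t<s/4\}$. The union of these balls has volume at least $cr_1^5=cs^{10}$.

*Case $\sigma>s/8$.* Let $t_i$ be the gap of $z_i$, for $i=1,2$. The first possibility above holds at $u$. Since $\langle N'_{x_i},X'x_i-X'u\rangle\ge0$, we get
$$0>\langle N'_u,P'z_i-X'u\rangle\ge t_i\langle N'_u,N'_{x_i}\rangle-|N'_u-N'_{x_i}| .$$
Hence $|N'_u-N'_{x_i}|\ge s/4$, and $|n(z_3)-n(z_i)|\ge s^2/32$. Lemma 2.3 with $\rho=s^2/64$ shows that the branches at $z_1,z_2,z_3$ differ at $b_0$. By uniqueness, enlarging $\rho$ only extends a branch. So we have three everywhere distinct branches on $B(b_0,cs^2)$.

In both cases the points with three preimages fill a volume of at least $cs^{10}$. By Lemma 2.2 they lie within $5\eta$ of $\Phi_R(S)$.

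The surface $\partial K$ is a $1$-Lipschitz image of a unit sphere. So $S$ is covered by $C\eta^{-2}$ sets of $d$-diameter at most $\eta$, and the $5\eta$-neighbourhood of $\Phi_R(S)$ has volume at most $C\eta$. Thus $s^{10}\le C\eta$. ∎

## 4. The mid-surface is almost embedded

We now start the proof of Theorem 1. From here on $c$, $C$ and implied constants depend only on $r$. We may assume that $\varepsilon$ is small in terms of $r$, and that $B(0,r)\subset K\subset B(0,1)$. Write $K_s$ for the closed $s$-neighbourhood of $K$.

Move $K'$ by an isometry so as to minimize
$$\delta=\max_S|X'-X| .$$
Four points of $\partial K$ span a simplex of volume at least $c$. Every point of $K$ is a Lipschitz function of its distances to them. So Theorem 2 gives $\delta\le C\varepsilon^{1/20}$.

In particular $X'$ is still positively oriented, and $K'\supset B(0,r/2)$. Both boundaries are $C$-bi-Lipschitz to the unit sphere by radial projection. This has two consequences.

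- For $z,w$ in the same half, $|\Phi_Rz-\Phi_Rw|\le C|z-w|+\varepsilon$.
- **(V)** If $X(S_0)$ has diameter $O(\delta)$ and $\eta\le\mu\le\delta$, then the $\mu$-neighbourhood of $\Phi_R(S_0)$ has volume $O(\mu\delta^2)$.

Put $\Lambda=\log(1/\varepsilon)$. We suppose that
$$\delta\ge\eta\Lambda^A,\tag{1}$$
and will reach a contradiction when the absolute constant $A$ is large enough.

**Convention.** For $\eta\le\lambda\le\delta$, the symbol $\omega(\lambda)$ denotes a quantity $C\delta(\lambda/\delta)^\alpha$, where $\alpha\in(0,1]$ is absolute. The constants $C$ and $\alpha$ may change between occurrences, but they do not depend on $A$. Thus $\omega(\omega(\lambda))$ and $\sqrt{\delta\,\omega(\lambda)}$ are again of the form $\omega(\lambda)$. The parameter $\lambda$ always lies in $[\eta,\delta]$.

Put $\Phi=P'-P$ and $\Psi=\frac12(P+P')=\frac12\Phi_{-I}$. Then
$$Q(z,w)=2\langle\Phi z-\Phi w,\Psi z-\Psi w\rangle.\tag{2}$$

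**Lemma 4.1.** *If $x,y\in S$ and $|\Psi x-\Psi y|\le\lambda$, then $|X'x-X'y|\le\omega(\lambda)$.*

*Proof.* Put $\xi=X'x-X'y$ and $s=|\xi|\le2\delta$. Then $Xx-Xy=-\xi+O(\lambda)$.

Suppose that $s\ge C\delta(\lambda/\delta)^\alpha$, with $C$ large and $\alpha$ small. Each radius below is at least $c\delta(s/\delta)^m$ for an absolute $m$. So all the required lower bounds in terms of $\lambda$ and $\eta$ hold. We construct three preimages of one point, contradicting Lemma 2.2.

*Step 1: an axis.* Choose a line through $p=Xx$ that meets $B(0,r/4)$ and whose unit direction $a$ satisfies $|a\cdot\xi|\ge cs$. Let $p^*$ be its other point on $\partial K$, and orient $a$ from $p^*$ to $p$. For both bodies, the normals $\nu$ at points within $O(\delta)$ of $p$ satisfy $a\cdot\nu\ge c$. Those within $O(\delta)$ of $p^*$ satisfy $a\cdot\nu\le-c$. Exchanging the names of $x$ and $y$ if necessary, assume $a\cdot\xi>0$.

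*Step 2: a rotation.* For $z=(x,-t)$ and $w=(y,t')$, with $t,t'\ge0$, put
$$D'=P'z-P'w=\xi-t'N'_y,\qquad D=Pz-Pw=Xx-Xy+tN_x .$$
The condition $a\cdot D=a\cdot D'$ defines a segment joining the two axes of the $(t,t')$-quadrant. On it, $t+t'\asymp s$.

By convexity, $N'_y\cdot\xi\le0$ and $N_x\cdot(Xx-Xy)\ge0$. Hence $|D'|^2-|D|^2\ge t'^2-C\lambda s>0$ at the end $t=0$. Likewise this difference is negative at the end $t'=0$. Fix a point of the segment where $|D|=|D'|$.

There $D'\cdot\xi\ge s^2$ and $D\cdot\xi\le0$, so $|D'-D|\ge s\ge c|D|$. Hence $D'=RD$ for a rotation $R$ about the direction $a$, through an angle in $[c,\pi]$. Put $b_0=\Phi_Rz=\Phi_Rw$. For all $(v,t)\in M$,
$$\Phi_R(v,t)-b_0=(I-R)(Xv-p)+O(\delta+|t|),\qquad a\cdot\Phi_R(v,t)=a\cdot n(v,t)+O(\delta).\tag{3}$$

The axis crosses $\partial K$ uniformly transversally. So, by (3), a point with gap $O(\delta)$ and image $b_0+O(\delta)$ has its foot within $O(\delta)$ of $p$ or $p^*$. For the same reason, (H) holds at such points with $\ell=C\delta$.

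*Step 3: two preimages near $p$.* One of $z,w$ has gap at least $cs$. It gives a branch on $B(b_0,r_1)$, where $r_1=cs^2/\delta$. Slide the other point by $r_1/2$. This gives a branch with values in the other half, defined on a ball $B_2\subset B(b_0,r_1)$ of radius $r_2=cr_1^2/\delta$. By (V), some $b\in B_2$ has distance at least $\mu=cr_2^3/\delta^2$ from $\Phi_R(S)$.

*Step 4: a third preimage near $p^*$.* Parametrize $\partial K$ near $p^*$ by the projection $\zeta$ of $Xv-p^*$ to $a^\perp$. Consider the cylinder $|t|\le C_1\delta$, $|\zeta|\le C_2\delta$, choosing first $C_1$ and then $C_2$ large. By (3), the linear homotopy from $\Phi_R-b$ to the isomorphism $(\zeta,t)\mapsto(I-R)\zeta-ta$ has no zero on its boundary.

So $\Phi_Ru=b$ for some $u$ in the cylinder. The gap of $u$ is at least $\mu$. The branch at $u$ with $\rho=\mu/2$ gives a third preimage of $b$ under $\tilde\Phi_R$. ∎

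**Lemma 4.2.** *Let $z,w$ lie in the same half, with $\Psi z,\Psi w\in K_{10\delta}$ and $|\Psi z-\Psi w|\le\lambda$. Then $|z-w|\le\omega(\lambda)$.*

*Proof.* We first show that $\Psi|_S$ has winding number $0$ or $1$ about every point farther than $\omega(\eta)$ from $\Psi(S)$.

Let $W$ be a bounded component of $\mathbb R^3\setminus\Psi(S)$ that does not contain $0$. It lies within $\delta$ of $\partial K$. Take finitely many continuous functions $\chi_j\ge0$, supported in balls $B(\Psi x_j,\eta)$, with $\sum\chi_j\le1$ and with equality on $\Psi(S)$. Put
$$J(y)=y+\sum_j\chi_j(y)(Xx_j-\Psi x_j).$$
Then $|J(y)-y|\le\delta$. By Lemma 4.1, $|J(\Psi x)-Xx|\le\omega(\eta)$ for $x\in S$.

Follow $J$ by the radial projection to $\partial K$, and then by $\Psi\circ X^{-1}$. The resulting map $\overline W\to\Psi(S)$ moves points of $\partial W$ by at most $\omega(\eta)$. By degree theory, its image contains every point of $W$ farther than $\omega(\eta)$ from $\partial W$. The image misses $W$, so there is no such point. This proves the assertion.

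By Lemma 2.2, a point farther than $\omega(\eta)$ from $\Phi_{-I}(S)$ therefore has at most one $\tilde\Phi_{-I}$-preimage in each half.

The gaps of $z$ and $w$ are $O(\delta)$. At points with such gaps, $\Phi_{-I}$ is twice the chart map plus $O(\delta)$. So (H) holds with $\ell=C\delta$. Put $s=|n(z)-n(w)|$. We may assume that $z$ has gap at least $s/2$.

Unless $s\le\omega(\lambda)$, we can do the following. Take the branch at $z$ with $\rho=s/4$, on a ball of radius $r_1=cs^2/\delta\ge8\lambda$. Slide $w$ by $r_1/4$, and take the branch there with $\rho=r_1/8$. Its ball has radius $r_2=cr_1^2/\delta$ and lies inside the first ball. The two branches have disjoint images, since their values of $n$ differ. By the previous paragraph and (V), $r_2^3\le\omega(\eta)\delta^2$.

So $s\le\omega(\lambda)$ in every case. The $\Psi$-images of the two feet are then within $\lambda+s$ of each other, and Lemma 4.1 finishes the proof. ∎

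## 5. The mid-surface is almost convex

Let $\Omega$ be the complement of the unbounded component of $\mathbb R^3\setminus\Psi(S)$. Put
$$H=\operatorname{conv}\Omega\subset K_\delta,\qquad g=\operatorname{dist}(\cdot,\Omega).$$
Points of $K$ at depth more than $\delta$ lie in $\Omega$. Hence $g\le2\delta$ on $K_\delta$.

Every $y\notin\Omega$ has $\Psi$-preimages $z_\pm(y)\in M_\pm$, because the winding number of $\Psi$ about $y$ is $0$ on $S$ and $1$ at infinity. We choose the lexicographically smallest preimages, which are Borel functions of $y$. Their gaps are at least $2g(y)$. Put
$$T_\pm(y)=\Phi(z_\pm(y)),\qquad V=T_+-T_- .$$

If $0<g(y)\le\lambda$, choose $x_0\in S$ with $|\Psi x_0-y|\le\lambda$. Lemma 4.2 gives:
$$\text{every $\Psi$-preimage of $y$ is within $\omega(\lambda)$ of $x_0$; in particular }|V(y)|\le\omega(\lambda).\tag{4}$$

The next lemma improves (4) in directions in which the surface is nearly straight.

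**Lemma 5.1.** *Let $0<g(y)\le\lambda$. Let $e$ be a unit vector and $L>0$, with $y\pm Le\in K_{10\delta}$. Then $|e\cdot V(y)|\le\omega(\lambda)\,\delta/L$.*

*Proof.* Put $\theta=\delta/L$, and note that $L\le2$. By (4) we may assume that $\theta$ is small.

Let $\nu$ be a normal of either body at a point $v$ within $O(\delta)$ of $y+[-\frac34L,\frac34L]e$. Since $\nu\cdot(y\pm Le-v)\le C\delta$, we have
$$|\nu\cdot e|\le C\theta.\tag{5}$$
Applying this at $Xx_0$ shows that the segment $y+[-L,L]e$ is within $O(\delta)$ of a supporting plane of $K$. It is therefore within $O(\delta)$ of $\partial K$. Choose $u\in S$ with $Xu=y+\frac L2e+O(\delta)$.

*Claim.* If $Xx=y+O(\delta)$, then every unit speed shortest path $\gamma$ on $\partial K$ from $Xx$ to $Xu$ has $\dot\gamma(0)=e+O(\theta)$.

The chord $[Xx,Xu]$ has direction $e+O(\theta)$. By (5), its radial projection to $\partial K$ has unit tangent $e+O(\theta)$. Hence $d(x,u)\le e\cdot(Xu-Xx)+C\theta^2L$, which says that
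$$\int|\dot\gamma-e|^2\le C\theta^2L .$$
By Cauchy–Schwarz, $\gamma(t)=y+te+O(\delta)$, so (5) holds along $\gamma$. Also $|\dot\gamma(t_1)-e|\le C\theta$ for some $t_1$.

Write $\ddot\gamma=-\kappa N$, with $\kappa\ge0$. Put $m=|\dot\gamma(0)-e|$ and $a=y-(y\cdot e)e$. Along $\gamma$ we have $N\cdot a=N\cdot\gamma+O(\theta)\ge c$. Therefore
$$c\int_0^{t_1}\kappa\le a\cdot(\dot\gamma(0)-\dot\gamma(t_1))\le C(m+\theta).$$
Using (5) again,
$$\tfrac12m^2=1-e\cdot\dot\gamma(0)\le C\theta^2+C\theta\int_0^{t_1}\kappa\le C\theta(m+\theta).$$
This proves the claim.

By the first variation formula, $d(x,u)+e\cdot Xx$ is $C\theta$-Lipschitz for $d$ on the region $Xx=y+O(\delta)$. The same argument applies to $d'(x,u)+e\cdot X'x$ and $d'$. Subtract the two functions and evaluate at the feet $x_\pm$ of $z_\pm(y)$. By (4),
$$|e\cdot(\Phi x_+-\Phi x_-)|\le\theta\,\omega(\lambda)+2\varepsilon .$$
Finally, $\Phi z_\pm=\Phi x_\pm+n(z_\pm)$, and $|e\cdot n(z_\pm)|\le\theta\,\omega(\lambda)$ by (4) and (5). Since $\varepsilon\le\eta\delta\le2\eta\theta$, the lemma follows. ∎

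Fix $\rho=\omega(\eta)$, at least $3\eta$ and at least the bound in Lemma 4.2 for $\lambda=\eta$.

**Lemma 5.2.** *Let $[y_0,y_1]\subset K_{10\delta}$ have length $L\ge\eta$ and direction $e$, and suppose that $g\ge2\rho$ on it. Let $g^*$ be the maximum of $g$ on it, and let $t_0$ be the gap of $z_+(y_0)$. Then*
$$e\cdot(T_+y_1-T_+y_0)\ge\frac{(g^*-t_0-2\rho)_+^2}{4L}-C\eta\delta,\qquad e\cdot(T_-y_1-T_-y_0)\le C\eta\delta .$$

*Proof.* Divide the segment into pieces of length between $\eta/2$ and $\eta$. Lift the division points by $z_+$. The lifts have gap at least $4\rho$, and consecutive lifts are within $\rho$ of each other.

Start at the first lift. From the current lift $z$, step to the first later lift $w$ outside $U(z,\rho)$, and call this a *full step*. If there is no such lift, step to the last one. In either case the lift preceding $w$ lies in $U(z,\rho)$. So $|n-n(z)|<2\rho$ on $[z,w]$, and this segment lies in $M_+$.

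Let $l=|\Psi w-\Psi z|\ge\eta/2$. By (2), the step increases $e\cdot\Phi$ by $Q(z,w)/2l$. By Lemma 2.1, this is at least $\rho^2/4l$ for a full step. For the last step it is at least $-C\varepsilon(l+\delta)/l\ge-C\eta\delta$.

If there are $j$ full steps, they contribute at least $j^2\rho^2/4L$, by Cauchy–Schwarz. All lifts have gap at most $t_0+2(j+1)\rho$, so $g^*\le t_0+(j+2)\rho$. This proves the first inequality. The second follows in the same way, with the sign of $Q$ reversed. ∎

**Lemma 5.3.** *We have $g\le\Lambda\,\omega(\eta)$ on $H$.*

*Proof.* We first show that if $y\pm2v\in H$, then
$$g(y)\le\tfrac12\big(g(y+v)+g(y-v)\big)+\omega(\eta).\tag{6}$$
Write nearest points of $\Omega$ to $y\pm v$ as $m\pm Le$, with $|e|=1$. Since $g$ is $1$-Lipschitz, it suffices to show that $g(m)\le\omega(\eta)$. Since $g\le2\delta$ on $H$, we have $m\pm2Le\in K_{5\delta}$.

Assume that $g(m)>3\rho$. Let $[y_0,y_1]$ be the maximal subsegment of $m+[-L,L]e$ that contains $m$ and on which $g\ge2\rho$. Then $g(y_0)=g(y_1)=2\rho$. By (4) and Lemmas 5.1 and 5.2,
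$$\frac{(g(m)-\omega(\eta))_+^2}{8L}-C\eta\delta\le e\cdot(Vy_1-Vy_0)\le\frac{\omega(\eta)\delta}{L}.$$
This gives $g(m)\le\omega(\eta)$, which proves (6).

Now parametrize any segment in $H$ by $s\in[0,1]$. Let $\omega_0$ be the error term in (6), and consider
$$g(s)-8\omega_0\log\big(s(1-s)\big)\qquad\text{on }[\eta,1-\eta].$$
For $2\eta\le s\le\frac12$, the mean of its values at $s/2$ and $3s/2$ exceeds its value at $s$. This follows from (6), because $4\log\frac43>1$. The other half of the interval is symmetric. So the maximum is attained within $2\eta$ of $0$ or $1$. Hence
$$g\le\max(g(0),g(1))+\Lambda\,\omega(\eta)$$
on the segment.

Every point of $H$ lies in a tetrahedron with vertices in $\Omega$, and hence on a segment joining two opposite edges. Applying the last inequality twice finishes the proof. ∎

Fix $h_1=\Lambda\,\omega(\eta)$ such that $h_1\ge3\rho$ and $g\le h_1$ on $H$.

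**Proposition 5.4.** *Let $h_1\le h\le\delta/4$. Suppose that the fivefold dilate of $[y_0,y_1]$ about its midpoint lies in the shell $\{h_1\le\operatorname{dist}(\cdot,H)\le h\}$. Then*
$$|\langle T_+y_1-T_+y_0,\,y_1-y_0\rangle|\le q:=h\,\omega(h)+\delta\,\omega(h_1).$$

*Proof.* Write $y_1-y_0=Le$, with $|e|=1$. If $L\le4h$, the bound follows from Lemma 4.2. Let $L>4h$. By Lemma 5.2,
$$-C\eta\delta\le e\cdot(T_+y_1-T_+y_0)\le e\cdot(Vy_1-Vy_0)+C\eta\delta .$$
By the symmetry between the two ends, it suffices to bound $L\,e\cdot Vy_1$ from above.

Let $p$ be the point of $H$ nearest to $y_1+Le$, and let $e'$ be the direction of $p-y_1$. Then $|e'-e|\le2h/L$. Let $y_2$ be the first point of $[y_1,p]$ at distance $2\rho$ from $H$. Then $|y_2-y_1|\ge\rho$ and $g(y_2)\le2h_1$. The points $y_2\pm\frac L2e'$ are within $4h$ of the dilated segment, so they lie in $K_{10\delta}$. Lemmas 5.2 and 5.1 give
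$$e'\cdot Vy_1\le e'\cdot Vy_2+C\eta\delta\le\omega(h_1)\delta/L .$$
Also $|(e-e')\cdot Vy_1|\le\omega(h)h/L$, by (4). Adding the two bounds completes the proof. ∎

## 6. A linear estimate

This section is independent of the preceding ones.

**Proposition 6.1.** *Let $\Gamma\subset B(0,3)$ be a smooth closed convex surface enclosing $B(0,r/2)$. Suppose that its second fundamental form satisfies $\mathrm{II}\ge\kappa$, where $0<\kappa\le\frac12$. Let $\tau:\Gamma\to\mathbb R^3$ be smooth, with $|\tau|+|d\tau|\le1/\kappa$. Suppose that, for some $\beta\ge\kappa$,*
$$|\langle d\tau(u),u\rangle|\le\beta\,\mathrm{II}(u,u)\qquad\text{for all tangent vectors }u .$$
*Then there are a skew matrix $Z$ and a vector $b$ such that $|\tau(y)-Zy-b|\le C\beta\log(1/\kappa)$ on $\Gamma$, where $C$ depends only on $r$.*

*Proof.* **Notation.** Write $\Gamma=\{\nu/p(\nu):\nu\in\mathbb S^2\}$. Then $p\asymp1$ is the support function of the polar body $B^*$. For a function $\phi$ on $\mathbb S^2$, put $\mathsf D\phi=\nabla^2\phi+\phi I$. In this parametrization $\mathrm{II}\asymp\mathsf Dp$.

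Let $d\mu=\det\mathsf Dp\,d\nu$. This is the area measure of $\partial B^*$, parametrized by the normal. Norms and unmarked integrals refer to $\mu$. Define
$$\sigma_\phi=(\mathsf Dp)^{-1}\mathsf D\phi,\qquad|\sigma_\phi|^2=\operatorname{tr}\sigma_\phi^2,\qquad\mathcal L\phi=\operatorname{tr}\sigma_\phi,\qquad\mathcal E(\phi)=-\int\phi\,\mathcal L\phi .$$

The cofactor tensor $\operatorname{cof}\mathsf D\phi$ is divergence free. Hence $\int\phi_1\operatorname{cof}\mathsf D\phi_2:\mathsf D\phi_3\,d\nu$ is symmetric in its three arguments; this is the symmetry of mixed volumes. So $\mathcal L$ is a self-adjoint elliptic operator. It annihilates linear functions, and $\mathcal Lp=2$. The same symmetry gives
$$\int p\,|\sigma_\phi|^2=\int p\,(\mathcal L\phi)^2-\int\phi\,\mathcal L\phi .$$
Consequently
$$\|\sigma_\phi\|_2\le C\big(\|\mathcal L\phi\|_2+\|\phi\|_2\big).\tag{7}$$
This inequality, and (8)–(10) below, extend to $\phi\in W^{2,2}$ by density.

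**Step 1: an equation for the radial component.** Write $\tau=\psi\nu+U$, with $U$ tangent to $\mathbb S^2$. Differentiating $\tau$ and $y=\nu/p$ gives
$$p^2\langle d\tau(v),dy(v)\rangle=\langle\nabla_v(pU-\psi\nabla p),v\rangle+\psi\,\mathsf Dp(v,v).$$
Pair this identity with $\operatorname{cof}\mathsf D\phi$ and integrate over $\mathbb S^2$. The first term on the right disappears, and the hypothesis yields
$$\Big|\int\psi\,\mathcal L\phi\Big|\le C\beta\int|\sigma_\phi| .\tag{8}$$
After subtracting from $\tau$ a constant vector of size $O(1/\kappa)$, we may assume that $\psi$ is orthogonal to the linear functions.

**Step 2: a Sobolev inequality.** Suppose that $\int\phi=0$. Let $w$ be harmonic in $B^*$ with normal derivative $\phi$. Let $\mathrm{II}_*$ be the second fundamental form of $\partial B^*$, and $\nabla_*$ the tangential gradient there. Reilly's formula [R] states that
$$\int_{B^*}|D^2w|^2=\int\Big(2\nabla_*\phi\cdot\nabla_*w-\mathrm{II}_*(\nabla_*w,\nabla_*w)-\phi^2\operatorname{tr}\mathrm{II}_*\Big).$$
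By Cauchy–Schwarz, the right side is at most
$$\int\big(\mathrm{II}_*^{-1}(\nabla_*\phi,\nabla_*\phi)-\phi^2\operatorname{tr}\mathrm{II}_*\big)=\mathcal E(\phi).$$

The body $B^*$ is $C$-bi-Lipschitz to a ball. Apply the Poincaré inequality and the trace embedding $H^1(B^*)\to L^4(\partial B^*)$ to the gradient of $w$. We obtain
$$\min_{b\in\mathbb R^3}\|\phi-b\cdot\nu\|_4^2\le C\,\mathcal E(\phi)\qquad\text{if }\int\phi=0.\tag{9}$$

A general $\phi$ can be written as $\phi_0+tp$ with $\int\phi_0=0$. Then $\mathcal E(\phi)=\mathcal E(\phi_0)-2t^2\int p$. Since $\|b\cdot\nu\|_2\asymp|b|$, it follows that
$$\|\phi\|_4^2\le C\big(|\mathcal E(\phi)|+\|\phi\|_2^2\big).\tag{10}$$

**Step 3: an $L^2$ bound.** We have $2\int\phi=\int p\,\mathcal L\phi$ for every $\phi$. So, by (9), the kernel of $\mathcal L$ consists of the linear functions. We can therefore solve $\mathcal L\phi=\psi$.

Write $\phi=\phi_0+tp$ as above. Then $|t|\le C\|\psi\|_2$ and $\mathcal L\phi_0=\psi-2t$. After subtracting a linear function, (9) gives $\|\phi_0\|_2^2\le C\|\phi_0\|_2\|\psi\|_2$. Thus $\|\phi\|_2\le C\|\psi\|_2$. Now (7) and (8) give
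$$\|\psi\|_2\le C\beta.\tag{11}$$

**Step 4: averages over small sets.** For small $m>0$ put
$$a(m)=\sup\Big\{\int\psi\zeta:\ 0\le\zeta\le\tfrac1m,\ \int p\zeta=1\Big\}.$$
We claim that $a(m)\le a(2m)+C\beta$ for $m\le m_0(r)$.

Let $\mathcal L_0\phi=\mathcal L\phi-2\phi/p$. Then $\mathcal L_0p=0$, and
$$-\int\phi\,\mathcal L_0\phi=\int p^2\,(\operatorname{cof}\mathsf Dp)\big(\nabla(\phi/p),\nabla(\phi/p)\big)\,d\nu .$$
Given an admissible $\zeta$, minimize
$$-\frac12\int\phi\,\mathcal L_0\phi+\int\Big(\frac1{2m}-\zeta\Big)\phi$$
over nonnegative $\phi\in H^1$. The functional is coercive on this cone, because $\int(\frac1{2m}-\zeta)p>0$.

This is an obstacle problem with smooth coefficients and bounded data. So the minimizer lies in $W^{2,s}$ for every finite $s$ [KS, Ch. IV]. The function $\zeta_1=\zeta+\mathcal L_0\phi$ satisfies $\zeta_1\le\frac1{2m}$, with equality on $D=\{\phi>0\}$. Almost everywhere outside $D$ we have $\mathsf D\phi=0$, and hence $\zeta_1=\zeta\ge0$. Also $\int p\zeta_1=1$.

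So $\zeta_1$ is admissible for $a(2m)$, and
$$\mu(D)\le Cm,\qquad\|\mathcal L_0\phi\|_2\le Cm^{-1/2}.$$
By Hölder's inequality and (10),
$$\|\phi\|_2^2\le Cm^{1/2}\|\phi\|_4^2\le C\|\phi\|_2+Cm^{1/2}\|\phi\|_2^2 .$$
So $\|\phi\|_2\le C$ if $m_0$ is small. Then (7) gives $\int|\sigma_\phi|\le\mu(D)^{1/2}\|\sigma_\phi\|_2\le C$. By (8) and (11),
$$\int\psi\zeta=\int\psi\zeta_1-\int\psi\,\mathcal L\phi+2\int\psi\phi/p\le a(2m)+C\beta .$$
This proves the claim. Iterating it and using (11), we get $a(m)\le C\beta\log(1/m)$.

On a disk of radius $c\kappa^2$ about a maximum point of $\psi$, we have $\psi\ge\max\psi-\kappa$. This disk has $\mu$-measure at least $c\kappa^6$. So $\max\psi\le C\beta'$, where $\beta'=\beta\log(1/\kappa)$. The same holds for $-\psi$.

**Step 5: the whole field.** The argument works with any origin $o$ such that $|o|\le r/4$. So there are vectors $b_o$ with
$$\langle\tau(y)-b_o,\,y-o\rangle=O(\beta')\qquad(y\in\Gamma).$$
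Subtract the relation for $o=0$ from those for three orthogonal vectors $o$ of length $r/4$. This shows that $\tau(y)=Wy+b+O(\beta')$ for some matrix $W$ and vector $b$.

Hence $\langle Wy+b-b_0,y\rangle=O(\beta')$ on $\Gamma$. Evaluate this at the two points of $\Gamma$ on any line through $0$. It follows that the symmetric part of $W$ is $O(\beta')$. ∎

## 7. Proof of Theorem 1

We return to the setting of Sections 4 and 5, under assumption (1). Put $k=\delta\Lambda^{-m}$. We will choose the absolute constant $m\ge2$ first and then $A$, so that $k\ge\Lambda h_1$.

**A smooth surface around $H$.** Let $H^\circ$ be the polar body of $H$, and $\|\cdot\|$ the gauge function of $H$. Define
$$F(y)=k\log\Big(\frac1{|H^\circ|}\int_{H^\circ}e^{\xi\cdot y/k}\,d\xi\Big).$$
This function is smooth and strictly convex, and
$$(1-Ck)\|y\|+3k\log k\le F(y)\le\|y\|.\tag{12}$$
For the lower bound, integrate only over the copy of $H^\circ$ shrunk by the factor $k$ towards a maximizer of $\xi\cdot y$.

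Let $\mathbb E_y$ denote the mean for the probability density on $H^\circ$ proportional to $e^{\xi\cdot y/k}$. Define a Euclidean norm by
$$|u|_y^2=k^{-2}\,\mathbb E_y(\xi\cdot u)^2 .$$
The density is log-concave. So Borell's inequality [Bo] gives an absolute $c_0>0$ such that $\mathbb E_ye^{|\xi\cdot u|/k}\le2$ whenever $|u|_y\le c_0$. In particular the second and third absolute moments of linear forms are comparable. It follows that
$$|F(y+u)-F(y)|\le k\quad\text{if }|u|_y\le c_0,\qquad\big|\partial_u|v|_y^2\big|\le C|u|_y|v|_y^2,\tag{13}$$
where $\partial_u$ differentiates in $y$.

Let $\Gamma=\{F=1+2k\}$. This surface encloses $H$. By (12) and (13),
$$ck\le\operatorname{dist}(y+u,H)\le h:=Ck\Lambda\qquad\text{for }y\in\Gamma,\ |u|_y\le c_0.\tag{14}$$
In particular these ellipsoids are uniformly bounded, so $c|u|\le|u|_y\le C|u|/k$.

On $\Gamma$ we have $|\nabla F|\asymp1$, because $\nabla F=\mathbb E_y\xi$ and $\nabla F\cdot y\ge F(y)-F(0)\ge1$. A tangent vector $u$ satisfies $\mathbb E_y(\xi\cdot u)=0$. Therefore
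$$\mathrm{II}(u,u)\asymp D^2F(u,u)=k|u|_y^2.\tag{15}$$

**A smooth field.** Let $E_y=\{y':|y'-y|_y\le c_0/5\}$. Let $\theta_y$ be the probability density proportional to $\chi(|y'-y|_y^2)$, where $\chi$ is a fixed smooth bump function such that the support lies in $E_y$. The barycentre of $\theta_y$ is $y$. Together with (13), this gives
$$\int\partial_u\theta_y=0,\qquad\int y'\,\partial_u\theta_y(y')\,dy'=u,\qquad\int|\partial_u\theta_y|\le C|u|_y .$$

For $y$ near $\Gamma$ put $\tau(y)=\int T_+\theta_y$. Then $|\tau|\le C\delta$ and $|d\tau|\le C\delta/k$ on $\Gamma$.

Fix $y\in\Gamma$, and write $B(y',y'')=\langle T_+y'-T_+y'',y'-y''\rangle$. By (14) and Proposition 5.4, $|B|\le q$ on $E_y\times E_y$. Expanding $B$ gives
$$\iint B(y',y'')\,\partial_u\theta_y(y')\,\partial_u\theta_y(y'')\,dy'\,dy''=-2\langle d\tau(u),u\rangle .$$
So, by (15), $|\langle d\tau(u),u\rangle|\le C(q/k)\,\mathrm{II}(u,u)$ for tangent $u$.

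Integrating in $y''$ alone gives
$$\int B(y',y'')\,\partial_u\theta_y(y'')\,dy''=-\langle T_+y',u\rangle+(\text{an affine function of }y').$$
On $E_y$ the left side is $O(q|u|/k)$. Comparing its value at $y'=y$ with its $\theta_y$-mean, we find $|T_+y-\tau(y)|\le Cq/k$.

Apply Proposition 6.1 with $\kappa=\varepsilon$ and $\beta=Cq/k$. It gives a skew matrix $Z$ and a vector $b$ with
$$|T_+y-Zy-b|\le C\Lambda q/k\qquad(y\in\Gamma).$$
In particular $Z$ is bounded.

**Conclusion.** Let $x\in S$. The ray $t\mapsto\Psi(x,t)$, $t\ge0$, starts in $H$, so it meets $\Gamma$ at some point $y$. There $g(y)\le2h$. By (4), $|y-\Psi x|\le\omega(h)$ and $|T_+y-\Phi x|\le\omega(h)$. Therefore, on all of $S$,
$$\big|X'-X-\tfrac12Z(X+X')-b\big|\le\delta':=C\Lambda q/k+\omega(h).$$

Since $Z$ is skew, $(I-\frac12Z)^{-1}$ has norm at most $1$, and $R=(I-\frac12Z)^{-1}(I+\frac12Z)$ is a rotation. So $|X'-RX-b'|\le\delta'$ for some vector $b'$. The minimality of $\delta$ gives $\delta\le\delta'$.

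Recall that
$$q=h\,\omega(h)+\delta\,\omega(h_1),\qquad h=C\delta\Lambda^{1-m},\qquad h_1\le C\delta\Lambda^{1-\alpha A},$$
where the last bound comes from (1). Here $\alpha>0$ is the smallest of the finitely many absolute exponents used above. Dividing $\delta\le\delta'$ by $\delta$, we obtain
$$1\le C\Lambda^{2-\alpha(m-1)}+C\Lambda^{m+1+\alpha(1-\alpha A)}.$$

Choose $m$ so that the first exponent is negative. Then choose $A$ so that the second is negative and $\alpha A>m+2$. For small $\varepsilon$, the last condition ensures $k\ge\Lambda h_1$, and the displayed inequality is false.

So (1) fails for all sufficiently small $\varepsilon$. That is, $\delta<\varepsilon^{1/2}\log^A(1/\varepsilon)$, which proves Theorem 1. ∎
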